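# Symplectomorphisms of circle bundles via holomorphic cylinders

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(M,\omega)$ be a closed aspherical symplectic four-manifold with a free symplectic circle action, for instance the product of a circle with a hyperbolic fibred three-manifold. We prove that homotopic symplectomorphisms of $M$ are smoothly isotopic, that Hamiltonian loops are contractible in $\mathrm{Diff}(M)$, and that $\mathrm{Symp}(M,\omega)\to\mathrm{Diff}(M)$ vanishes on all higher rational homotopy groups. The proof counts foliations of $M$ by holomorphic cylinders of infinite area.

## 1. Introduction

Let $(M,\omega)$ be a closed symplectic four-manifold. Its diffeomorphism group can have much topology which homotopy theory does not see, and one would like to know how much of it is carried by symplectomorphisms. This paper treats that question for circle bundles over three-manifolds.

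### 1.1 Context and questions

Budney–Gabai [BG], Watanabe [Wat] and Kang–Park–Taniguchi [KPT] have constructed exotic diffeomorphisms, and exotic families of them, supported in $S^1\times D^3$ or $D^4$. This gives weight to the following questions.

- **(Q1)** Are homotopic symplectomorphisms of $(M,\omega)$ smoothly isotopic?
- **(Q2)** What is the image of $\pi_k\mathrm{Symp}(M,\omega)\to\pi_k\mathrm{Diff}(M)$ for $k\ge1$?

For tori, compare the open problems in [MS2, Chapter 14]. Some hypothesis is needed in (Q1): surfaces of general type can carry symplectomorphisms which are exotic as diffeomorphisms [YZ].

The classical positive results, beginning with Gromov [Gr] and McDuff [Mc], use foliations by holomorphic spheres. An aspherical manifold has none. The closest earlier result in the aspherical case is due to Lou and Zhang [LZ]. Building on [Gr, Ev], they show that no non-trivial family of diffeomorphisms supported in a standard $D^4$ or $S^1\times D^3$ inside $T^4$ can be deformed into symplectomorphisms.

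Our substitute for spheres is related to a question from dynamics.

- **(Q3)** Do holomorphic foliations with non-compact leaves survive large tame deformations of the almost complex structure?

On tori, Moser proved a perturbative persistence theorem [Mo], and Bangert found one entire curve for every almost complex structure tamed by a linear form [Ba].

### 1.2 Results

Throughout, $(M,\omega)$ is closed and connected, and carries a free circle action preserving $\omega$. We assume that $M$ is aspherical, which excludes only $S^2\times T^2$.

**Theorem 1.1.**

1. *Homotopic symplectomorphisms of $(M,\omega)$ are smoothly isotopic.*
2. *A loop in $\mathrm{Symp}(M,\omega)$ with contractible orbits is contractible in $\mathrm{Diff}(M)$.*
3. *For $k\ge2$, the image of $\pi_k\mathrm{Symp}(M,\omega)\to\pi_k\mathrm{Diff}(M)$ is a torsion group.*

Examples include $T^2\times\Sigma_g$ for all $g\geq1$, and $S^1\times N$ for every closed oriented aspherical fibred three-manifold $N$. By Friedl and Vidussi [FV], every symplectic cohomology class on a four-manifold with a free circle action contains an invariant form. Hamiltonian loops have contractible orbits (see [LMP]), so (2) implies that Hamiltonian $M$-bundles over $S^2$ are smoothly trivial.

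Let $\mathrm{Diff}_h(M)$ be the group of diffeomorphisms homotopic to the identity. Let $\Omega$ be the space of symplectic forms cohomologous to $\omega$.

**Corollary 1.2.** *The orbit map $\mathrm{Diff}_h(M)\to\Omega$ is injective on $\pi_0$, and on $\pi_k\otimes\mathbb Q$ for $k\ge2$.*

In contrast with [LZ], there is no condition on supports. We also answer (Q3) for these manifolds.

**Theorem 1.3.** *For every $\omega$-tame $J$, the manifold $M$ has a $C^1$ foliation whose leaves are $J$-holomorphic cylinders and tori.*

### 1.3 Outline

We study holomorphic cylinders whose circles are homotopic to an orbit. A foliation by such cylinders determines a circle fibration of $M$, up to isotopy. If each tame $J$ had a unique such foliation, Theorem 1.1 would follow from the contractibility of the space of these $J$.

We prove a substitute for uniqueness. Each relevant foliation has finitely many torus leaves whose deformations control those of the whole foliation. Over a generic ball of almost complex structures, the foliations therefore form a compact oriented manifold. This manifold is a null-homology for the given family of symplectomorphisms.

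Several of the tools have antecedents. Obtaining non-compact curves as limits of spheres, after changing $J$ far away, is the method of [Ba]; see [Kr] for cylinders. Winding numbers are used as in [HWZ] and, for bounded solutions, [BMV]. Lemma 3.2 is an analogue of exponential separation for parabolic equations [PT], and Lemma 5.1 is an argument of the type introduced by Pliss [Pl].

### 1.4 Further questions

All the isotopies constructed here are smooth. We do not determine the kernel of $\pi_0\mathrm{Symp}\to\pi_0\mathrm{Diff}$, even for $T^4$. Our argument is also homological, which leaves the following open.

- **(Q4)** Is the image in Theorem 1.1(3) zero?

## 2. Preliminaries

### 2.1 Circle bundles

Write $S^1=\mathbb R/\mathbb Z$. Let $V$ generate the action, let $p_0:M\to N$ be the quotient map, and let $e\in\pi_1M$ be the central class of an orbit. The form $\eta=-\iota_V\omega$ is closed, nowhere zero and pulled back from $N$. Let $M_e$ be the cover with fundamental group $\langle e\rangle\cong\mathbb Z$. Its deck group $\pi_1N$ is torsion-free.

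Except in Section 4.4, Sections 2–5 use $\omega$ only to tame a compact family $\{J_t\}_{t\in W}$ of almost complex structures. We may therefore replace $\omega$ by a nearby invariant form in a rational class. After rescaling, $\eta=d\mu$ for a fibration $\mu:N\to S^1$ with connected fibre $\Sigma$ of positive genus. In particular $N$ is Haken.

By the Duistermaat–Heckman formula, the circle bundle is trivial over $\Sigma$. So $\{\mu=0\}\subset M$ has a collar
$$(-\delta_0,\delta_0)\times S^1\times\Sigma,\qquad \omega=d\mu\wedge d\theta+\omega_\Sigma .$$
Fix an invariant metric which is a product on this collar.

Let $\widehat M$ be the infinite cyclic cover on which $\mu$ is real-valued. For an integer $R>0$, let $Y_R$ be obtained from $\{|\mu|\le R\}\subset\widehat M$ by attaching two infinite product ends.

### 2.2 Holomorphic curves

We use the following standard facts about dimension four.

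**(H1)** Curves without a common component meet in isolated points of positive index, which persist under perturbation of the curves and of $J$. A proper curve covers a simple one. A simple curve which is a smooth limit of embedded curves is embedded. See [MW] and [MS1, Appendix E].

**(H2)** Consider a symplectic $S^2$-bundle over a surface of positive genus. For every tame $J$, the $J$-spheres in the fibre class are embedded and foliate the manifold, and they depend continuously on $J$ [Mc].

**(H3)** Let $W$ be an oriented ball, and let $\{J_t\}_{t\in W}$ be generic in its interior. The tuples $(t,T_1,\dots,T_m)$, with $t$ an interior point and the $T_i$ disjoint embedded $J_t$-tori of square zero, form a manifold of dimension $\dim W$. It is oriented by the determinant lines of the normal Cauchy–Riemann operators. An invertible normal operator has a sign, which is constant along paths of invertible operators and is $+1$ for complex-linear ones. See [MS1, Ta].

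### 2.3 An a priori bound

Let $X$ be $\widehat M$ or some $Y_R$, and let $\gamma$ be a loop in $X$ homotopic to an orbit. Its *action* is
$$a(\gamma)=\mu(\gamma(0))+\int_C\omega,$$
where $C$ is a based homotopy from the orbit through $\gamma(0)$ to $\gamma$. This is well defined since $e$ is central and $\pi_2X=0$. Along a homotopy of loops, $a$ changes by the area swept out.

We use the coordinate $z=s+i\theta$ on $\mathbb R\times S^1$.

**Lemma 2.1.** *Let $J$ be an almost complex structure on $X$ with $|J|\le1/c$ and $\omega(\cdot,J\cdot)\ge c|\cdot|^2$. Let $v:\mathbb R\times S^1\to X$ be $J$-holomorphic, and suppose its loops $v_s=v(s,\cdot)$ are homotopic to an orbit and have bounded length. Then, with constants independent of $v$, $R$ and $J$ for given $c$:*

- *$v$ has bounded energy on unit annuli, and is uniformly Hölder continuous on them;*
- *$|a(v_s)-\mu(v(s,\theta))|\le C$, and $\frac{d}{ds}a(v_s)\ge1/C$.*

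*Proof.* Put
$$E(s)=\int_{S^1}|dv|^2\,d\theta,\qquad g(s)=a(v_s)-\int_{S^1}\mu(v_s)\,d\theta .$$
We have $\frac d{ds}a(v_s)\ge c_1E$, while the derivative of the second term is $O(\sqrt E)$. Hence
$$g'\ge \tfrac12c_1E-C_1. \tag{2.1}$$

For fixed $n$, the slabs $\{j\le\mu\le j+n\}$, $j\in\mathbb Z$, in all the spaces $X$ have finitely many isomorphism types, and each is a deformation retract of its $X$. By Arzelà–Ascoli, $|g(s)|$ is therefore bounded by a fixed function of the length of $v_s$, and so by a fixed function of $E(s)$. With (2.1), this gives a constant $G$ such that
$$|g|\ge G\ \Longrightarrow\ g'\ge1 .$$
If $g$ reached $G$ it would be unbounded in forward time. If it reached $-G$ it would be unbounded in backward time. But $g$ is bounded by hypothesis, so $|g|<G$. Integrating (2.1) now bounds the energy on unit annuli.

Let $\mathcal E(r)$ be the energy on a disc of radius $r\le\frac14$, and $\ell(r)$ the length of the image of its boundary. Then $\mathcal E(r)\le C\ell(r)^2$. For short boundaries this is the isoperimetric inequality together with $\pi_2X=0$; for long ones it follows from the energy bound. Thus $\mathcal E(r)\le Cr\,\mathcal E'(r)$, and Morrey's lemma gives the Hölder bound.

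The last two assertions follow from $|g|<G$, the Hölder bound, and a lower bound on the length of essential loops. ∎

Consequently, suppose such maps $v_n$ have $v_n(0)$ bounded and are holomorphic for structures converging locally uniformly to a smooth $J$. Then a subsequence converges locally uniformly, and weakly in $W^{1,2}_{loc}$, to a $J$-holomorphic map. The convergence is in $C^\infty_{loc}$ if that of the structures is.

**Definition 2.2.** For $J$ tame on $M$, a *$J$-cylinder* is a $J$-holomorphic map $\mathbb R\times S^1\to M_e$ with bounded derivative whose loops represent $e$.

By Lemma 2.1, $\mu$ grows linearly along a cylinder, so cylinders are proper. The $J_t$-cylinders, $t\in W$, form a compact space modulo deck transformations.

## 3. Cauchy–Riemann operators on the cylinder

In this section we consider equations
$$\bar\partial\xi+B\xi=0 \tag{3.1}$$
for a complex-valued function $\xi$, where $B(z)$ is real-linear, measurable, and satisfies $|B|\le b$. Every statement about $s\to+\infty$ has a counterpart at $-\infty$. It is obtained from $z\mapsto-z$, which reverses winding numbers.

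### 3.1 Winding numbers

A solution satisfies $\bar\partial\xi=\beta\xi$ for a function $\beta$ with $|\beta|\le b$, which we extend by zero to the whole cylinder. Put
$$\varphi=2\int_0^s\!\!\int_{S^1}\beta\,d\theta\,ds+(\coth\pi z-\operatorname{sgn}s)*\beta .$$
The convolution kernel is integrable, and $\bar\partial\varphi=\beta$. So
$$\xi=e^{\varphi}F,\qquad F\text{ holomorphic},\qquad |\varphi(z)-\varphi(z')|\le Cb\,(1+|z-z'|). \tag{3.2}$$
In particular, if $\xi\not\equiv0$, the winding number of $\xi(s,\cdot)$ is non-decreasing in $s$, and increases at each zero.

Call $\xi$ *$H$-regular* if it has no zeros and, on the universal cover of its domain,
$$|\log\xi(z)-\log\xi(z')|\le H(1+|z-z'|).$$
Call it *regular* if this holds for some $H$. A sequence of $H$-regular solutions, normalised at a point, subconverges locally uniformly in the interior. The limit is an $H$-regular solution for a weak-$*$ limit of the coefficients.

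**Lemma 3.1.** *A non-zero solution on $\{s\ge0\}$ of at most exponential growth is regular on some $\{s\ge s_0\}$. If it is bounded, with non-negative winding number for large $s$, then it is eventually $H(b)$-regular, where $H(b)\geq Cb$ depends only on $b$.*

*Proof.* In (3.2), $F$ has at most exponential growth. So $F=e^{2\pi kz}(c+o(1))$ with $c\ne0$, where $k$ is the eventual winding number. If $\xi$ is bounded then $2\pi k\le Cb$. ∎

### 3.2 A gap between growth rates

**Lemma 3.2.** *Given $b$ and $H$, there are $L\ge1$ and $\delta>0$ with the following property. Let $\xi,\zeta$ be $H$-regular solutions on $[-1,L+1]\times S^1$ of two equations (3.1) whose coefficients differ by at most $\delta$. If $\xi$ has larger winding number than $\zeta$, then*
$$|\xi/\zeta|(L,0)\ \ge\ 2\,|\xi/\zeta|(0,0).$$

*Proof.* It suffices to find $L$ giving the factor $4$ when the two equations coincide. The existence of $\delta$ then follows by compactness.

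Let $q=\xi/\zeta$, which has winding number $k\ge1$. For $c>0$, let $w(s,c)$ be the winding number of $q(s,\cdot)$ about $c$. Since $\xi-c\zeta$ is a non-zero solution, $w(s,c)$ is non-decreasing in $s$. It equals $k$ if $c<\min|q(s,\cdot)|$, and $0$ if $c>\max|q(s,\cdot)|$. Hence
$$\min|q(s,\cdot)|\le\max|q(s',\cdot)|\qquad\text{for }s\le s'.$$

Suppose the claim fails for arbitrarily large $L$, and normalise $|\xi(0)|=|\zeta(0)|=1$. By the last inequality and regularity, $|q|$ is then bounded above and below on $[0,L]\times S^1$ in terms of $H$. Passing to a limit, we get a pair of solutions with $|q|$ bounded above and below on $\{s\ge0\}$.

For this pair, let $c_*\in(0,\infty)$ be the supremum of those $c$ with $w(s,c)\ge1$ for some $s\geq 0$. Translate by a sequence $s_n\to\infty$, rescale both solutions by the same positive constant, and pass to a limit $(\xi_\infty,\zeta_\infty)$. These have different winding numbers, so $\xi_\infty-c_*\zeta_\infty$ is not identically zero. Choose a circle $\{s\}\times S^1$ on which it does not vanish.

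For large $n$, the number $w(s+s_n,c)$ is then constant for $c$ in a fixed neighbourhood of $c_*$. It is $\le0$ for $c>c_*$. But it is $\ge1$, for large $n$, at some $c\le c_*$ in that neighbourhood. This is a contradiction. ∎

Call a solution on the whole cylinder *central* if it is regular and has winding number zero.

**Corollary 3.3.** *A real linear combination of central solutions which vanishes at one point vanishes identically.*

*Proof.* Otherwise the combination $\chi$ has positive winding number near $+\infty$ or negative winding number near $-\infty$. At that end, Lemmas 3.1 and 3.2 give $|\chi/\zeta|\to\infty$ for every central $\zeta$. This is impossible for a finite combination of central solutions. ∎

## 4. Foliations by cylinders

### 4.1 Compactness

**Definition 4.1.** A *$J$-foliation* $\mathcal F$ is a partition of $M_e$ into images of embedded $J$-cylinders, called *leaves*. It is *invariant* if the deck group preserves it.

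The parametrisation of a leaf is unique up to translation. We write $u_x$ for the leaf with $u_x(0)=x$. We say that $\mathcal F_n\to\mathcal F$ if $x_n\to x$ implies that the corresponding leaves converge in $C^\infty_{loc}$.

**Lemma 4.2.** *If $J_n\to J$ smoothly, with $J$ tame, then any sequence of $J_n$-foliations subconverges to a $J$-foliation.*

*Proof.* By Lemma 2.1, after passing to a subsequence the sets of parametrised leaves converge locally in the Hausdorff sense. The limit is a set of $J$-cylinders covering $M_e$.

Each limit cylinder is proper and induces an isomorphism on $\pi_1$. It is therefore simple, and so embedded by (H1).

Consider two convergent sequences of leaves. If their images agree infinitely often, they differ by translations, which are bounded because $\mu$ grows linearly. Their limits then have the same image. Otherwise the leaves are eventually disjoint, and by (H1) the limits are disjoint or have the same image. ∎

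Applied to a constant sequence, this shows that $u_x$ is continuous in $x$.

### 4.2 Regularity

The triples $(t,\mathcal F,x)$, with $\mathcal F$ a $J_t$-foliation, form a compact space modulo deck transformations. So the leaves have uniform tubular neighbourhoods, which we parametrise using $J_t$-Hermitian metrics.

By the same compactness there are $\rho>\rho'>0$ with the following property. Let $y$ be a normal vector to a leaf $u$ at $s+i\theta$, with $0<|y|\le2\rho$. Then the leaf through $y$ contains the graph of a nowhere zero, $C^1$-small section $\xi$ over $[s-3,s+3]\times S^1$. This section depends continuously on $y$, and $|\xi|\ge\rho'$ if $|y|\ge\rho/2$.

Trivialise the normal bundle of $u$ so that these sections have winding number zero. More precisely, choose the unitary trivialisation in this class whose connection form $A_s\,ds+A_\theta\,d\theta$ has $\partial_\theta A_\theta=0$ and $A_s(s,0)=0$. It is unique up to a constant. The function $A_\theta$ is bounded by compactness, and $\partial_sA_\theta$ and $\partial_\theta A_s$ are determined by the curvature. So the connection form is uniformly bounded with all its derivatives.

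In these coordinates $J_t$ is standard along $u$. The equation for a holomorphic graph is therefore $\bar\partial\xi=Q(z,\xi,\partial\xi)$ with $Q(z,0,\cdot)=0$. We rewrite it as
$$\bar\partial\xi+B_\xi\,\xi=0, \tag{4.1}$$
where $B_\xi\to B_0$ uniformly as $\xi\to0$ in $C^1$. The operator $D_u=\bar\partial+B_0$ is the normal Cauchy–Riemann operator of $u$.

Fix a bound $b$ for the $B_\xi$, with room to spare. Let $H=H(b)$, and let $L,\delta$ be as in Lemma 3.2.

**Lemma 4.3.** *The plane field $T\mathcal F$ is $C^1$, and convergence of foliations implies $C^1_{loc}$ convergence of plane fields. The non-zero normal fields along a leaf $u$ which are parallel for the linear holonomy are exactly the central solutions of $D_u$. They are $H$-regular.*

*Proof.* Let $u_n\to u$ be leaves distinct from $u$. Write $u_n$ as a graph $\xi_n$ over the maximal interval $(\alpha_n,\alpha'_n)\ni0$ on which $|\xi_n|<\rho$. These intervals exhaust $\mathbb R$. By (3.2),
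$$\log\xi_n=\varphi_n+\sum_{k\in\mathbb Z}c_{n,k}\,e^{2\pi kz}.$$

If $\alpha_n'$ is finite, then $|\xi_n|\ge\rho'$ on that end circle, so $\log\xi_n$ has bounded oscillation there. Hence $|c_{n,k}|\le Ce^{-2\pi k\alpha_n'}$ for $k>0$. If $\alpha'_n=\infty$, these coefficients vanish by the proof of Lemma 3.1. The same reasoning applies to $k<0$ at the other end.

So the non-constant part of the sum tends to zero locally uniformly. It follows that $\xi_n/|\xi_n(0)|$ subconverges in $C^\infty_{loc}$ to an $H$-regular central solution of $D_u$.

Taking $u_n$ through the normal vector $y/n$, we obtain a central solution $\zeta^y$ with $\zeta^y(0)=y$, for each $y\ne0$. By Corollary 3.3 it is unique and linear in $y$. By uniqueness and $H$-regularity, it depends continuously on $(t,\mathcal F,u)$.

Thus the leaf through the point with coordinates $(z,y)$ is the graph of $\zeta^y+o(|y|)$ in $C^1_{loc}$, as $(z,y)\to0$. This shows that $T\mathcal F$ is differentiable at $u(0)$, with derivative continuous in $(t,\mathcal F,u)$. It also identifies the linear holonomy. ∎

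### 4.3 Circle fibrations

Let $p$ be a $C^1$ submersion from $M$ onto a three-manifold, whose fibres are circles oriented so as to represent $e$. Let $Z$ be a continuous vector field on the base. We call $(p,Z)$ *admissible* if $\omega(\tilde Z,V_p)>0$ for every lift $\tilde Z$ of $Z$, where $V_p$ is positively tangent to the fibres.

For given $p$, the admissible $Z$ form a convex set. The maps $p:M\to N$ for which this set is non-empty form an open subset of $C^1(M,N)$. Let $\mathcal A$ be its path component containing $p_0$.

Now let $\mathcal F$ be an invariant foliation. The function $x\mapsto a(u_x(0,\cdot))-\mu(x)$ descends to $M$, and is continuous together with its leafwise derivative. Mollify it in foliation charts, and approximate the result by a smooth function $f$. Since the action increases along leaves, the closed form $\nu=\eta+df$ satisfies
$$[\nu]=[\eta],\qquad \nu(\partial_su)>0\ \text{ for all leaves }u. \tag{4.2}$$
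The smooth closed forms satisfying (4.2) make up a convex set, and the inequality is open in $\mathcal F$.

The $C^1$ line field $T\mathcal F\cap\ker\nu$ cuts each leaf into circles representing $e$. No non-trivial deck transformation preserves one of them, since $\pi_1N$ is torsion-free. They are thus the orbits of a free $C^1$ circle action on $M$, and the fibres of a $C^1$ submersion $p$. Moreover $T\mathcal F=dp^{-1}(\mathbb RZ)$ for an admissible pair $(p,Z)$.

If $(\mathcal F',\nu')$ is near $(\mathcal F,\nu)$, the line fields are $C^1$-close by Lemma 4.3. Taking the centre of mass of $p$ along each new circle gives a submersion $p'$ with the new circles as fibres. It depends continuously on $(\mathcal F',\nu')$ in the $C^1$ topology.

**Definition 4.4.** An invariant foliation is *standard* if its circles are the fibres of some $p\in\mathcal A$.

By the previous paragraph, this property is independent of $\nu$ and locally constant in $(t,\mathcal F)$.

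### 4.4 An example

Here $\omega$ is the original, unperturbed form. By Calabi [Ca], the nowhere zero closed form $\eta$ is harmonic for some metric on $N$. So there is a closed two-form $\sigma$ on $N$ with $\eta\wedge\sigma$ nowhere zero. Choose its sign so that $\omega\wedge\sigma>0$ on $M$.

Let $J_*$ be an invariant compatible almost complex structure preserving the symplectic plane field $\ker\sigma\subset TM$. The commuting fields $V$ and $-J_*V$ generate an invariant $J_*$-foliation $\mathcal F_*$. It is standard, with $p=p_0$.

**Lemma 4.5.** *Every $J_*$-cylinder is a leaf of $\mathcal F_*$.*

*Proof.* For such a cylinder $v$ we have $v^*\sigma\ge0$, with equality exactly where $dv$ takes values in $\ker\sigma$. The $\sigma$-area enclosed by the contractible loop $p_0(v_s)$ is therefore non-decreasing in $s$. It is bounded, by compactness.

So every limit of translates of $v$ towards either end lies in a leaf, where the enclosed area is zero. The enclosed area thus vanishes for all $s$, and $v^*\sigma=0$. ∎

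## 5. Deforming a foliation

Fix $t_0\in W$, put $J=J_{t_0}$, and let $\mathcal F$ be an invariant $J$-foliation.

### 5.1 Sinks and sources

A *sink* is a torus leaf in $M$ whose linear holonomy contracts as $s\to+\infty$. Its *basin* is the open set of points whose leaves are asymptotic to it. By Lemma 4.3 and the implicit function theorem, a sink has a unique continuation to any nearby invariant foliation. *Sources* are defined in the same way at $-\infty$.

Let $\mathcal K\subset M$ be the set of $x$ for which $D_{u_x}$ has an $H$-regular solution $\xi$ on $\{s>-2\}$, of positive winding number, with
$$|\xi(s,0)|\le2|\xi(0,0)|\qquad\text{for all }s\ge0.$$
This set is compact. Call a sink *strong* if it meets $\mathcal K$, and *weak* otherwise. We use the same terms, symmetrically, for sources.

**Lemma 5.1.** *There are finitely many strong sinks, and their basins cover $\mathcal K$. Every strong sink of a nearby invariant foliation is the continuation of one of them.*

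*Proof.* Let $x\in\mathcal K$, with solution $\xi$, and put $m_j=|\xi(jL,0)|$. Let $h_j$ be the holonomy from the normal disc at $u_x(jL,0)$ to the normal disc at $u_x((j+1)L,0)$. By Lemmas 3.2 and 4.3,
$$\|dh_j(0)\|\le \frac{m_{j+1}}{2m_j}.$$
The ratios $m_{j+1}/m_j$ are bounded below, and the $dh_j$ are equicontinuous. So $h_j$ is $\frac23(m_{j+1}/m_j)$-Lipschitz on a disc of radius $r$ independent of $j$.

The sequence $m_j$ is bounded. Hence infinitely many $j$ satisfy $m_k\le2m_j$ for all $k\ge j$. For such $j$, the composite $h_{k-1}\circ\dots\circ h_j$ is defined on the disc of radius $r/2$, and is $2(2/3)^{k-j}$-Lipschitz there.

Choose two such indices $j<k$ which are far apart, but whose base points are very close in $M$. Sliding along leaves from the $k$-th disc to the $j$-th, we obtain a contraction of the closed disc of radius $r/2$ into itself. Its fixed point lies on a leaf preserved by a deck transformation which shifts $\mu$. That leaf is a sink, and $x$ lies in its basin.

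Since $\xi$ is bounded, $u_x(s,0)\in\mathcal K$ for arbitrarily large $s$. So this sink is strong. Distinct basins are disjoint and open, and finiteness follows from the compactness of $\mathcal K$.

Finally, suppose $\mathcal F_n\to\mathcal F$ and $x_n\in\mathcal K(\mathcal F_n)$ converge to $x$. Then $x\in\mathcal K$, so $x$ lies in the basin of a strong sink. For large $n$, the point $x_n$ lies in the basin of its continuation. ∎

For the rest of this section, fix a finite tuple $T=(T_1,\dots,T_m)$ of distinct sinks and sources which includes all the strong ones. Let $\mathcal N_T$ be a small neighbourhood of $(t_0,T)$ in the space of pairs $(t,T')$, where $T'$ is a tuple of $J_t$-holomorphic tori.

### 5.2 Uniqueness

For a loop $\gamma$, let $d(\gamma)$ be its $C^0$ distance from the set of loops $u_x(0,\cdot)$ of $\mathcal F$. A cylinder, an end of a cylinder, or a foliation is *$\varepsilon$-close* to $\mathcal F$ if all its loops have $d\le\varepsilon$.

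By unique continuation, a $J$-cylinder with $d(v_s)=0$ for one $s$ is a leaf. So if $t$ is near $t_0$ and $d(v_s)$ is small, a $J_t$-cylinder $v$ is $C^\infty$-close to a leaf on any prescribed bounded neighbourhood of that circle. The trivialisations of Section 4.2, and equation (4.1), therefore carry over to $\varepsilon$-close ends. For an $\varepsilon$-close foliation they agree with its own trivialisations.

Let $u,v$ have $\varepsilon$-close positive ends. We say that $v$ *twists around $u$ at $+\infty$* if an end of $v$ is a graph $\xi\not\equiv0$ over an end of $u$, with $|\xi|\le\rho$ and non-zero winding number for large $s$. The sign of the twisting is the sign of that number. Two leaves of one foliation do not twist around each other.

**Lemma 5.2.** *For small enough $\varepsilon>0$ and $\mathcal N_T$, the following holds. Let $(t,T')\in\mathcal N_T$. Let $u,v$ be $J_t$-cylinders whose positive ends are $\varepsilon$-close to $\mathcal F$, and suppose neither twists at $+\infty$ around a lift of any $T_i'$. Then $v$ does not twist positively around $u$ at $+\infty$. The same holds for negative twisting at $-\infty$.*

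*Proof.* Suppose we have counterexamples $u_n,v_n$, with graphs $\xi_n$, for $\varepsilon_n\to0$ and $(t_n,T^n)\to(t_0,T)$. By Lemma 3.1 we may translate far along the end, so that $\xi_n$ is $H$-regular on $\{s>-2\}$. Since $\xi_n$ is bounded, we may also arrange that
$$|\xi_n(s,0)|\le2|\xi_n(0,0)|\qquad\text{for }s\ge0.$$

After deck transformations and passing to a subsequence, $u_n$ converges to a leaf $u$. We have $\xi_n(0)\to0$, since otherwise the limit would be a second leaf with positive winding number about $u$. Thus $\xi_n\to0$ uniformly on $\{s\ge0\}$, together with its derivatives.

A limit of $\xi_n/|\xi_n(0)|$ shows that $u(0)$ projects into $\mathcal K$. By Lemma 5.1, $u$ is asymptotic to a lift of a sink $T_i$.

A fixed iterate of the return map of $T_i$ contracts all small normal discs by a factor $4$. On intervals of bounded length, $u_n$ is uniformly $o(1)$-close to a leaf. So, given any small $r$, for large $n$ the cylinder $u_n$ passes through the normal disc of radius $r$, and does so again at each later return.

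For large $n$, the corresponding lift of $T^n_i$ is therefore a graph $\zeta_n$ over an end of $u_n$, as $C^1$-small as we wish. In particular we may assume $|B_{\xi_n}-B_{\zeta_n}|\le\delta$.

By hypothesis, either $\zeta_n\equiv0$ or $\zeta_n$ has winding number zero for large $s$. In the second case, Lemmas 3.1 and 3.2 give $|\xi_n/\zeta_n|\to\infty$ as $s\to\infty$. In both cases $\xi_n-\zeta_n$ eventually has positive winding number. So $v_n$ twists around a lift of $T_i^n$, which is a contradiction. ∎

**Proposition 5.3.** *For $\varepsilon$ small and $(t,T')\in\mathcal N_T$, at most one $J_t$-foliation is $\varepsilon$-close to $\mathcal F$ and has all lifts of the $T'_i$ as leaves. Such a foliation is invariant.*

*Proof.* Take leaves $u,v$ of two such foliations through a common point. Both are close there to the same leaf of $\mathcal F$. Write $v$ as a graph $\xi$ over $u$, on the maximal interval around that point where $|\xi|<\rho$.

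At a finite endpoint, $u$ and $v$ approximate two leaves of $\mathcal F$ at distance about $\rho$, so the winding number there is zero. Since $\xi$ has a zero, either $\xi\equiv0$, or $v$ twists around $u$ positively at $+\infty$ or negatively at $-\infty$. Lemma 5.2 excludes twisting, so the foliations agree.

Deck translates of the foliation satisfy the same hypotheses, so it is invariant. ∎

### 5.3 Existence

We shall use linking numbers. Let $u$ be a leaf of the foliation defined by an admissible pair $(p,Z)$, and let $\gamma$ be a loop in $M_e\setminus u$. In the universal cover of the base, the loop $p(\gamma)$ bounds a disc. Let $\mathrm{lk}(\gamma,u)$ be the intersection number of that disc with the flow line $p(u)$.

We choose the sign so that $\mathrm{lk}(v_{s'},u)-\mathrm{lk}(v_s,u)$ is the intersection number of $v|_{[s,s']\times S^1}$ with $u$. Loops in other leaves have linking number zero. For a graph over a leaf of $\mathcal F$, the linking number is the winding number.

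**Proposition 5.4.** *Suppose $\mathcal F$ is standard, and let $\varepsilon'>0$. Let $(t_n,T^n)\to(t_0,T)$ in $\mathcal N_T$. For large $n$, there is a $J_{t_n}$-foliation which is $\varepsilon'$-close to $\mathcal F$ and has all lifts of the $T_i^n$ as leaves.*

*Proof.* We may assume that $\varepsilon'\le\varepsilon$, and that $\varepsilon'$ is small compared with $\rho$.

*Step 1: smoothing.* Write $T\mathcal F=dp^{-1}(\mathbb RZ)$ with $p\in\mathcal A$. Approximate $p$ in $C^1$ by smooth submersions, and the circles $p(T_i)$ in $C^1$ by smooth circles. Approximate $Z$ uniformly by smooth fields $Z_n$ tangent to those circles.

The preimages of these circles, and the tori $T_i^n$, both converge to $T_i$ in $C^1$. After composing with diffeomorphisms tending to the identity in $C^1$, we obtain smooth admissible pairs $(p_n,Z_n)\to(p,Z)$ for which each $T_i^n$ is a leaf.

Let $J_n^\sharp$ be rotation by a right angle in $dp_n^{-1}(\mathbb RZ_n)$ and in its orthogonal complement, for a fixed $J$-Hermitian metric. Then $J_n^\sharp$ is smooth, and $J^\sharp_n\to J$ uniformly.

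*Step 2: adding ends.* Since $p\in\mathcal A$, there is a path of admissible pairs from $(p,Z)$ to $(p_0,Z_0)$, parametrised by $r\in[0,1]$, where $Z_0=\partial_\mu$ on the collar. The tame complex structures preserving a given symplectic plane form a contractible space. So the plane fields along this path are preserved by a path $I^r$ of continuous tame structures. We take $I^0=J$, and $I^1$ smooth and a product on the collar, with $I^1\partial_\mu=\partial_\theta$ there.

Approximate the path of pairs by a smooth path from $(p_n,Z_n)$ to $(p_0,Z_0)$, and lift it to the infinite cyclic covers. Given $R$, let $r$ be a function of $\mu$, with $r=0$ for $|\mu|\le R+2n$ and $r=1$ for $|\mu|\ge R'-1$. If the integer $R'$ is large and $r$ varies slowly, the result is again a proper submersion with an admissible vector field. Extend it over the product ends of $Y=Y_{R'}$, and call the resulting foliation $\mathcal G_0$.

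The fibres of this submersion have uniformly bounded length, and their action increases at a definite rate along the flow. So the leaves of $\mathcal G_0$ are cylinders joining the two ends. Along them $\mu$ is increasing, up to an error independent of $n$ and $R$.

These leaves are holomorphic for a smooth structure $J^\sharp$ which equals $J_n^\sharp$ on $\{|\mu|\le R+n\}$, is uniformly close to $I^r$, and is a product on the ends. In particular $J^\sharp$ is tame, with a constant $c$ independent of $n$ and $R$.

*Step 3: a family of foliations.* Let $\chi(\mu)$ be a cut-off function, equal to $1$ for $|\mu|\le R-1$ and to $0$ for $|\mu|\ge R$. For $\lambda\in[0,1]$ put
$$A=(1-\lambda\chi)J^\sharp+\lambda\chi J_{t_n},\qquad J^\lambda=A\,(-A^2)^{-1/2}.$$
For large $n$ this is a uniformly tame almost complex structure, close to $J$ on $\{|\mu|\le R+n\}$. It preserves every plane preserved by both $J^\sharp$ and $J_{t_n}$.

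Compactify each end of $Y$ by a holomorphic copy of $\Sigma$. Rescaling $d\mu\wedge d\theta$ on the ends gives a symplectic $S^2$-bundle on which all the $J^\lambda$ are tame. By (H2) it is foliated by $J^\lambda$-spheres, each meeting each added surface once and transversally.

We obtain foliations $\mathcal G_\lambda$ of $Y$, continuous in $\lambda$ and starting at $\mathcal G_0$. Their leaves are cylinders whose loops approach orbits at both ends, so Lemma 2.1 applies to them uniformly. The leaves of $\mathcal G_0$ which follow lifts of the $T^n_i$ through the middle of $Y$ are leaves of every $\mathcal G_\lambda$.

Work in the cover of $Y$ with fundamental group $\langle e\rangle$. Let $v$ be a leaf of $\mathcal G_\lambda$, and $\ell$ a leaf of $\mathcal G_0$ missing the loop $v_s$. Then:

- **(a)** If $\ell$ is also a leaf of $\mathcal G_\lambda$, then $\mathrm{lk}(v_s,\ell)=0$.
- **(b)** If $v([s,\infty)\times S^1)\subset\{\mu>R\}$, then $\mathrm{lk}(v_s,\ell)\le0$. If $v((-\infty,s]\times S^1)\subset\{\mu<-R\}$, then $\mathrm{lk}(v_s,\ell)\ge0$.

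Indeed, the linking number vanishes far along an end unless $v$ and $\ell$ meet at infinity. This gives (a). For (b), move $\ell$ slightly so that they do not meet at infinity, and use positivity of intersections in the region where $J^\lambda=J^\sharp$.

*Step 4: the leaves stay close to $\mathcal F$.* Let $\Delta(\lambda)$ be the maximum of $d(v_s)$ over the leaves $v$ of $\mathcal G_\lambda$ and those $s$ with $|a(v_s)|\le R+n/2$. It is continuous in $\lambda$. We claim that for large $n$, and for all $R$,
$$\Delta(0)<\varepsilon'\qquad\text{and}\qquad\Delta(\lambda)\ne\varepsilon'\ \text{ for all }\lambda .$$

If not, there are sequences $n\to\infty$, $R_n$, $\lambda_n$, with leaves $v^n$ attaining the maximum at $s=0$. After deck transformations, Lemma 2.1 gives a limiting $J$-cylinder $v$ with $d(v_0)\ge\varepsilon'$. So $v$ is not a leaf of $\mathcal F$.

The flow lines of $Z_n$ converge to those of $Z$, because the latter are unique by Lemma 4.3. They also leave compact sets uniformly, because the action increases along them. Hence linking numbers pass to the limit.

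Let $u$ be the leaf of $\mathcal F$ through $v(0)$. By (H1), $\mathrm{lk}(v_s,u)$ is non-decreasing and non-constant. It is therefore positive for large $s$, or negative for large $-s$. By symmetry, assume the former. If $\lambda_n=0$, this already contradicts (a). So assume $\Delta(\lambda_n)=\varepsilon'$.

Suppose that $R_n+n/2-a(v^n_0)$ is bounded along a subsequence. Then for each fixed $s$, the hypothesis in the first part of (b) holds for large $n$. This gives $\mathrm{lk}(v_s,u)\le0$, a contradiction.

So that quantity tends to infinity, and the positive end of $v$ is $\varepsilon'$-close to $\mathcal F$. A loop within $\varepsilon'$ of a loop of $\mathcal F$ can link $u$ only if the latter loop passes within $\varepsilon'$ of $u$. Thus $v$ twists positively around $u$ at $+\infty$. By (a), $v$ twists around no lift of any $T_i$, and neither does the leaf $u$. This contradicts Lemma 5.2, and proves the claim.

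It follows that $\Delta(1)<\varepsilon'$ for all $R$. Now fix $n$ and let $R\to\infty$. Since $J^1=J_{t_n}$ on $\{|\mu|\le R-1\}$, the proof of Lemma 4.2 shows that the lifts of $\mathcal G_1$ subconverge to the required foliation. ∎

### 5.4 Signs

A torus leaf has a flat oriented normal bundle with trivial holonomy along $e$. In particular it has square zero.

**Lemma 5.5.** *The normal operator of a weak sink or weak source is invertible, with sign $+1$.*

*Proof.* We treat a sink. Its normal operator annihilates the parallel sections of the flat connection $\nabla$, so it equals $\nabla^{0,1}$. More generally, consider such operators for any flat oriented plane bundle on this torus with trivial holonomy along $e$, and any complex structure on the bundle. Twisting $\nabla$ by a real multiple of $ds$ multiplies all solutions on the cylinder by an exponential $e^{\kappa s}$.

Suppose the parallel sections decay as $s\to\infty$. A non-zero element of the kernel has no zeros, since the bundle has degree zero. It lifts to a regular periodic solution on the cylinder. Its winding number cannot be zero, by Corollary 3.3, or negative, by Lemma 3.2. So it is positive.

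On a weak sink there is no solution of positive winding number which is bounded for $s\ge0$. Indeed, by Lemma 3.1 such a solution would give a point of $\mathcal K$. So the operator, which has index zero, is invertible. It stays invertible under twisting with $\kappa\ge0$, as long as the parallel sections still decay. Twist until their largest exponential growth rate is $-\kappa_0$, with $\kappa_0>0$ small.

Now deform the holonomy to the identity in $GL^+(2,\mathbb R)$, and the complex structure to a parallel one. Twist along the way, so as to keep the largest growth rate equal to $-\kappa_0$. The constants of Lemma 3.2 can be chosen uniformly along this path and for all small $\kappa_0$. If $\kappa_0$ is small enough, a periodic solution of positive winding number would then have to grow, which is absurd.

We have thus joined the normal operator to a complex-linear one through invertible operators. ∎

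## 6. Symplectic consequences

### 6.1 The moduli space of foliations

Let $k\ge0$, and let $W$ be the closed $(k+1)$-ball. Let $\phi_t$, $t\in\partial W$, be a smooth family of symplectomorphisms homotopic to the identity, equal to the identity at a base point.

Put $J_t=(\phi_t)_*J_*$ on $\partial W$. Extend this to a family of $\omega$-tame structures over $W$ which is generic in the sense of (H3). Only now perturb $\omega$ as in Section 2.1. Define
$$\mathcal M=\{(t,\mathcal F): t\in W,\ \mathcal F\text{ a standard invariant }J_t\text{-foliation}\}.$$

**Proposition 6.1.** *The space $\mathcal M$ is a compact oriented topological $(k+1)$-manifold. Its boundary is the sphere $\{(t,\phi_t\mathcal F_*):t\in\partial W\}$.*

*Proof.* Compactness follows from Lemma 4.2, since being standard is locally constant.

Near a point $(t_0,\mathcal F)$, choose $T$ as in Section 5.1. Continuation of sinks and sources maps a neighbourhood of this point continuously to $\mathcal N_T$. The map is injective by Proposition 5.3. By Propositions 5.3 and 5.4, it sends every neighbourhood of $(t_0,\mathcal F)$ onto a neighbourhood of $(t_0,T)$. Restricting to a compact neighbourhood, we see that it is a local homeomorphism there. For interior $t_0$, (H3) makes it an oriented chart.

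Compare two charts at a common point. By Lemma 5.1, both tuples contain all the strong sinks and sources of the foliation at that point. So each chart maps to the chart defined by the strong ones alone, by forgetting weak tori. These maps preserve orientation by Lemma 5.5.

For $t_0\in\partial W$, the only $J_{t_0}$-foliation is $\phi_{t_0}\mathcal F_*$, by Lemma 4.5. Its holonomy preserves an area form, so it has no sinks or sources. If it is standard, its chart is a neighbourhood of $t_0$ in $W$.

Thus $\partial\mathcal M$ is a union of components of the stated sphere, and it contains the base point. For $k\ge1$ it is the whole sphere by connectedness. For $k=0$ the same holds because a compact one-manifold has an even number of boundary points. ∎

*Proof of Theorem 1.3.* Take $k=0$ and $\phi_t=\mathrm{id}$. Choose the generic path $J_t$ to pass arbitrarily close to $J$. The two boundary points of $\mathcal M$ are joined by an arc, which surjects onto $W$. So there are invariant foliations for a sequence of structures converging to $J$.

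By Lemma 4.2 there is an invariant $J$-foliation, and by Lemma 4.3 it is $C^1$. The stabiliser of a leaf in $\pi_1N$ is a torsion-free discrete group of translations of $\mathbb R\times S^1$. So the leaves in $M$ are cylinders or tori. ∎

### 6.2 From fibrations to diffeomorphisms

Let $\mathcal D$ be the homotopy fibre of $\mathrm{Diff}(M)\to\mathrm{Map}(M,M)$ over the identity. It is a topological monoid. Let $\mathcal S$ be the homotopy fibre over $p_0$ of the inclusion of the $C^1$ submersions into $\mathrm{Map}(M,N)$.

**Lemma 6.2.** *The map $\mathcal D\to\mathcal S$ given by composition with $p_0$ has weakly contractible homotopy fibre over the base point.*

*Proof.* We may use smooth submersions instead of $C^1$ ones. The map $\psi\mapsto p_0\psi$ is a Serre fibration from diffeomorphisms to submersions, by Ehresmann's theorem with parameters. It is also a Serre fibration from $\mathrm{Map}(M,M)$ to $\mathrm{Map}(M,N)$.

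The two fibres over $p_0$ consist of the diffeomorphisms, respectively the continuous maps, which preserve every orbit. The inclusion of the first in the second is a weak equivalence onto a union of components, because the same is true of $\mathrm{Diff}(S^1)\to\mathrm{Map}(S^1,S^1)$. ∎

We also use the theorem that $\mathrm{Diff}(N)$ is weakly equivalent to the space of self-homotopy equivalences of $N$, for $N$ closed, orientable and Haken. It is due to Waldhausen, Hatcher and Ivanov [Wal, Ha1, Ha2, Iv].

*Proof of Theorem 1.1.* Since $M$ is aspherical, the group $\pi_k(\mathrm{Map}(M,M),\mathrm{id})$ vanishes for $k\ge2$. For $k=1$ it injects into $\pi_1M$ by evaluation. In each of the three parts, we are therefore given a based family $\phi_t$, $t\in S^k$, which is null-homotopic in $\mathrm{Map}(M,M)$. We may take it to be smooth in $t$. Lift $t\mapsto\phi_t^{-1}$ to a based map $\Phi:S^k\to\mathcal D$.

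Form $\mathcal M$ as in Section 6.1. Using a partition of unity, choose the form $\nu$ of (4.2) continuously on $\mathcal M$, equal to $(\phi_t^{-1})^*\eta$ on the boundary. There the circles are the fibres of $p_0\phi_t^{-1}$.

Let $\widetilde{\mathcal M}$ be the space of triples consisting of

- a point of $\mathcal M$;
- a $C^1$ submersion $p:M\to N$ whose fibres are the circles at that point;
- a homotopy from $p$ to $p_0$.

By Section 4.3, $p$ can be chosen continuously near any point of $\mathcal M$, and it is unique up to $C^1$ diffeomorphisms of $N$. So $\widetilde{\mathcal M}\to\mathcal M$ is a Serre fibration.

Since $N$ is aspherical and $p$ is surjective on $\pi_1$, precomposition with $p$ is a weak equivalence from $\mathrm{Map}(N,N)$ onto a union of components of $\mathrm{Map}(M,N)$. The fibre of $\widetilde{\mathcal M}\to\mathcal M$ is therefore weakly equivalent to the homotopy fibre of $\mathrm{Diff}(N)\to\mathrm{Map}(N,N)$ over the identity. This is weakly contractible, so $\widetilde{\mathcal M}\to\mathcal M$ is a weak equivalence.

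The composite of $\Phi$ with $\mathcal D\to\mathcal S$ factors through a lift of $\partial\mathcal M$ to $\widetilde{\mathcal M}$. By Proposition 6.1, it is zero in reduced homology. By Lemma 6.2, so is $\Phi$.

For $k=0$, this says that $\phi^{-1}$ is smoothly isotopic to the identity, which proves (1). For $k=1$, the group $\pi_1\mathcal D$ is abelian, so $\Phi$ is null-homotopic, which proves (2). For $k\ge2$, the rational Hurewicz map of a connected topological monoid is injective [MM]. So $\Phi$ has finite order, which proves (3). ∎

*Proof of Corollary 1.2.* By Moser's stability theorem, the orbit map is a Serre fibration onto a union of components of $\Omega$. Its fibre is $\mathrm{Symp}(M,\omega)\cap\mathrm{Diff}_h(M)$. By Theorem 1.1, this fibre lies in the identity component of $\mathrm{Diff}_h(M)$, and its higher homotopy groups have torsion image there. The result follows from the long exact sequence. ∎
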